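# An infinite Hilton theorem: the homotopy and homology groups of the Barratt–Milnor spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be the shrinking wedge of countably many $n$-spheres, $n\ge2$. We compute every homotopy group of $E$ in terms of homotopy groups of spheres, and every integral singular homology group of $E$. The canonical map from $\pi_k(E)$ to the Čech homotopy group is always injective, and we determine exactly when it is surjective. We also prove Brazas's conjecture on $\pi_{2n-1}$ of shrinking wedges, and show that injectivity fails for a shrinking wedge of finite simply connected polyhedra.

## 1. Introduction

The *shrinking wedge* of based spaces $X_1,X_2,\dots$ is their one-point union, topologized as a subspace of $\prod X_i$. Fix $n\ge2$ and put $d=n-1$. The *Barratt–Milnor sphere* $E=E_n$ is the shrinking wedge of $n$-spheres $S_1,S_2,\dots$. Let $\iota_i\in\pi_n(E)$ be the class of $S_i$, let $E_{>i}$ be the union of the spheres after $S_i$, and let $W_m=S_1\vee\dots\vee S_m$. The retractions $\rho_m:E\to W_m$ induce
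$$\Psi_k:\pi_k(E)\longrightarrow\check\pi_k(E)=\varprojlim_m\pi_k(W_m).$$

Hilton [H] computed $\pi_k(W_m)$ in terms of homotopy groups of spheres. The corresponding problem for $E$ is posed in [B1, B2, B3]. In [B2] it is called "perhaps the most fundamental problem" in the higher homotopy theory of Peano continua, and even $\pi_3(E_2)$ is listed as unknown.

### Previous results

- Barratt and Milnor [BM] proved that $H_q(E;\mathbb Q)$ is uncountable when $q>1$ and $q\equiv1\pmod d$.
- Eda and Kawamura [EK] proved that $E$ is $(n-1)$-connected and $\pi_n(E)\cong\mathbb Z^{\mathbb N}$.
- Kawamura [K] showed that $\pi_k(S^n)^{\mathbb N}$ is a summand of $\pi_k(E)$ and computed $\check\pi_{n+1}(E)$.
- Brazas [B2] computed a subgroup of $\pi_{2n-1}(E)$ formed by infinite sums of Whitehead products. He conjectured that it is complementary to Kawamura's summand.
- Brazas [B3] proved that $\check\pi_k(E)\cong\bigoplus_{w\ge1}\pi_k(S^{wd+1})^{\mathbb N}$ and that $\Psi_k$ is split surjective for $k\le2n-1$. For larger $k$ he constructed subgroups on which $\Psi_k$ is injective. He left open the injectivity of $\Psi_k$, and its surjectivity for $k>2n-1$.

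### New results

Let $x_1,x_2,\dots$ be noncommuting variables of degree $d$. Let $R_w$ be the group of all formal, possibly infinite, integer combinations of words of length $w$. Then $R=\bigoplus_wR_w$ is a graded ring, with bracket $[a,b]=ab-(-1)^{|a||b|}ba$. For $a\in R_w$ with $w\ge1$, define $\partial_ia\in R_{w-1}$ by
$$a=\sum_i x_i\,\partial_ia .$$
The *truncation* $\rho_ma$ is obtained by setting $x_j=0$ for $j>m$. Call $a$ a *Lie series* if every truncation is an integer combination of iterated brackets of the variables and of squares of such brackets of degree $1$, $3$ or $7$. A single variable counts as an iterated bracket.

Put $U_0=\mathbb Z$, and define recursively
$$L_w=\{\text{Lie series }a\in R_w:\ \partial_ia\in U_{w-1}\text{ for all }i\},\qquad U_w=L_w+\sum_{0<p<w}U_pU_{w-p}.$$
Here $U_pU_{w-p}$ consists of *finite* sums of products.

**Theorem A.** Let $n,k\ge2$.

1. $\Psi_k$ is injective.
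2. Every element of $\pi_k(E)$ is an infinite sum $\sum_i\kappa_i$ for a unique sequence of classes $\kappa_i$ of the following form. Each $\kappa_i$ is a finite sum of compositions $b\circ\gamma$, where $\gamma$ lies in a homotopy group of a sphere, and $b$ is an iterated Whitehead product whose entries are $\iota_i$ (at least once) and classes in $\pi_{<k}(E_{>i})$.
3. There is an isomorphism
$$\pi_k(E)\cong L_{(k-1)/d}\ \oplus\ \bigoplus_{w\ge1}\bigl(\operatorname{Tors}\pi_k(S^{wd+1})\bigr)^{\mathbb N},$$
where the first summand is omitted if $d\nmid k-1$.
4. $\Psi_k$ is surjective if and only if $\pi_k(S^{wd+1})=0$ for all $w\ge3$. In particular, $\Psi_k$ is bijective for $k\le3n-3$, and $\Psi_{3n-2}$ is not surjective.

**Theorem B.** The Pontryagin ring $H_*(\Omega E;\mathbb Z)$ is $U=\bigoplus_w U_w$. The group $\widetilde H_q(E;\mathbb Z)$ is torsion-free. It vanishes unless $q=wd+1$ with $w\ge1$, and
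$$H_{wd+1}(E;\mathbb Z)\cong U_w\Big/\sum_{0<p<w}U_pU_{w-p}.$$

For example, $\pi_3(E_2)$ is the group of all symmetric $\mathbb N\times\mathbb N$ integer matrices, and $H_3(E_2;\mathbb Z)$ is its quotient by those of finite rank.

**Theorem C.**

1. If $X$ is a shrinking wedge of $(n-1)$-connected CW complexes $X_i$, then
$$\pi_{2n-1}(X)\cong\prod_i\Bigl(\pi_{2n-1}(X_i)\oplus\Bigl(\pi_n(X_i)\otimes\prod_{j>i}\pi_n(X_j)\Bigr)\Bigr).$$
The tensor products are embedded by Whitehead products, and their product is the kernel of $\pi_{2n-1}(X)\to\prod_i\pi_{2n-1}(X_i)$. In particular, [B2, Conjecture 1.3] holds.
2. There is a shrinking wedge $X$ of finite simply connected polyhedra for which $\pi_4(X)\to\check\pi_4(X)$ is not injective.

### Method

Brazas and Kent [BK] prove, under a uniform small-homotopy hypothesis, that an essential loop in a disjointly tree-graded space survives the collapse of all but finitely many pieces. They cut a loop into a null sequence of loops, use canonical retractions to confine the null-homotopies, and glue small null-homotopies together.

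Theorem A(1) is an analogous statement for $E$ in higher dimensions. Their cutting takes place in a disc and is two-dimensional. We cut a homotopy class using the retractions themselves (§3). The resulting parts lie in fibres in which the later spheres have been unwound, much as in the generalized coverings of [BK]. Infinite concatenations of small homotopies also appear in [EK, B2].

The fibres involve $\Omega E$ again. The main work (§§4–5) is an induction on degree showing that they too are detected by finitely many spheres.

## 2. Conventions and classical facts

Spaces are Hausdorff, and maps and homotopies are based. Homology is singular, with integer coefficients unless others are shown. A *finite complex* is a finite connected CW complex. A *bouquet* is a finite wedge of spheres of dimensions at least $2$, or a point.

"Hurewicz image" refers to the ordinary Hurewicz map. We reserve $h$ for
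$$h:\pi_{j+1}(Y)=\pi_j(\Omega Y)\to H_j(\Omega Y).$$
A general reference for this section is [W].

**(2.1) Hilton–Milnor.** For a bouquet $G$ we have $\pi_k(G)=\bigoplus_b b\circ\pi_k(S^{\dim b})$, where $b$ runs over the basic Whitehead products and each $b\circ(-)$ is injective. Also $\Omega G$ is weakly equivalent to $\prod_b\Omega S^{\dim b}$. Collapsing some spheres of $G$ kills the summands that involve them and is injective on the sum of the others.

**(2.2) Loop homology.** For a bouquet $G$, the ring $H_*(\Omega G)$ is the tensor algebra on the images under $h$ of its spheres (Bott–Samelson), and $\Sigma\Omega G$ is homotopy equivalent to a wedge of spheres (James). In any space, $h[\alpha,\beta]=\pm[h\alpha,h\beta]$ (Samelson). Thus $H_*(\Omega W_m)=\mathbb Z\langle x_1,\dots,x_m\rangle$, and the degreewise inverse limit of these rings is $R$.

In $H_*(\Omega S^{q+1})=\mathbb Z[t]$, the image of $h$ is spanned by $t$ and the elements $ct^2$, where $c$ is the Hopf invariant of a class in $\pi_{2q+1}(S^{q+1})$. By (2.1) and Adams's Hopf invariant one theorem [A], a series $a$ is therefore a Lie series exactly when $\rho_ma\in h(\pi_*W_m)$ for all $m$.

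**(2.3) Fibres** (compare [G]). Let $Z$ be a CW complex. The homotopy fibre of the collapse $Z\vee Y\to Y$ is the union of $Z\times\Omega Y$ and the contractible path space of $Y$ along $*\times\Omega Y$. Since $*\to Z$ is a cofibration, collapsing the path space gives a homotopy equivalence, natural in $Y$, from this fibre to
$$(Z\times\Omega Y)/(*\times\Omega Y).$$
No condition on the basepoint of $Y$ is needed. The fibre is at least as highly connected as $Z$. Since the collapse has a section, we identify $\pi_k$ of the fibre with the kernel of $\pi_k(Z\vee Y)\to\pi_k(Y)$. Replacing $Y$ by a CW approximation does not change the weak homotopy type of $Z\vee Y$.

For $Z=S^n$, write $\Phi(Y)$ for the fibre. Naturally in $Y$,
$$\widetilde H_j(\Phi(Y))\cong H_{j-n}(\Omega Y).\tag{1}$$
If $Y$ is a bouquet or a finite product of simply connected spheres, then $\Phi(Y)$ is homotopy equivalent to a wedge of simply connected spheres, finitely many in each dimension.

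**(2.4) Splitting.** Let $f$ be a map from a bouquet $V$ to a wedge of simply connected spheres. If $f$ is split injective on homology, then it has a left homotopy inverse. Indeed, represent a basis of a complement by spheres and wedge these onto $V$. The extended map is a homology isomorphism, hence a homotopy equivalence.

**(2.5) The Hurewicz kernel.** If $Y$ is simply connected and $\alpha\in\pi_j(Y)$ has zero Hurewicz image, then $\alpha$ factors through a finite complex of dimension at most $j-1$. This is exactness of Whitehead's sequence [Wh] at $\pi_j$, applied to a CW approximation.

**(2.6) Multispherical classes.** Call a class in $H_j(Y)$ *multispherical* if it is an integer combination of images of fundamental classes under maps $M\to Y$, where each $M$ is a finite product of positive-dimensional spheres. All maps preserve this property.

The suspension $\Sigma M$ is homotopy equivalent to a bouquet, and a map $M\to\Omega Y$ factors through $\Omega\Sigma M$. Hence a multispherical class in $H_j(\Omega Y)$ comes from $H_j(\Omega G)$ for some map $G\to Y$, where $G$ is a bouquet of dimension at most $j+1$.

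## 3. Cutting along retractions

Let $X$ be the shrinking wedge of simply connected CW complexes $X_i$. Let $r_i$ be the retraction onto the tail $X_{\ge i}$, and let $F_i$ be the homotopy fibre of
$$r_{i+1}:X_{\ge i}=X_i\vee X_{>i}\longrightarrow X_{>i}.$$
We regard $\pi_k(F_i)\subset\pi_k(X_{\ge i})\subset\pi_k(X)$.

Every neighbourhood of the basepoint contains a tail. So any sequence of maps $f_i:S^k\to X_{\ge i}$ has a continuous infinite concatenation $\sum_if_i$.

**Proposition 3.1.** The space $X$ is simply connected. For $k\ge2$, the map
$$\theta:\pi_k(X)\to\prod_i\pi_k(F_i),\qquad \theta(\alpha)=(r_i\alpha-r_{i+1}\alpha)_i,$$
is an isomorphism. Its inverse is infinite concatenation.

*Proof.* Suppose that $f:S^k\to X$ satisfies $r_if\simeq r_{i+1}f$ for every $i$. Composing the $i$-th homotopy with $r_i$, we may assume that it lies in $X_{\ge i}$. Run it during the time interval $[1-2^{1-i},1-2^{-i}]$. These homotopies shrink to the basepoint, so together they extend continuously to a null-homotopy of $f$.

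This proves that $\theta$ is injective. It also proves that $\pi_1(X)=1$: each $F_i$ is simply connected, so $r_{i+1}$ is injective on $\pi_1(X_{\ge i})$, and the supposition holds for every loop.

Given $\kappa_i\in\pi_k(F_i)$, choose representatives $f_i$ in $X_{\ge i}$ and let $f=\sum_jf_j$. Let $\tau_i$ be the class of $\sum_{j>i}f_j$. Since $r_if_j$ is null-homotopic for $j<i$, we have $r_i[f]=\kappa_i+\tau_i$ and $r_{i+1}[f]=\tau_i$. Thus $\theta[f]=(\kappa_i)_i$. ∎

*Proof of Theorem C(1).* Each $F_i$ is $(n-1)$-connected, hence so is each tail, by Proposition 3.1. The classical formulas for a wedge of two $(n-1)$-connected spaces give
$$\pi_n(F_i)=\pi_n(X_i),\qquad \pi_{2n-1}(F_i)=\pi_{2n-1}(X_i)\oplus\bigl(\pi_n(X_i)\otimes\pi_n(X_{>i})\bigr),$$
with the tensor product embedded by the Whitehead product. Proposition 3.1 gives first $\pi_n(X_{>i})=\prod_{j>i}\pi_n(X_j)$, and then the stated formula.

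The map to $\prod_i\pi_{2n-1}(X_i)$ is the projection onto the first summands. For finite $X_i$, the product of the second summands is Brazas's subgroup $\mathcal W_{2n-1}(X)$, by [B2, Theorem 1.1]. His conjecture asserts that this subgroup is the kernel. ∎

From now until §9 we take $X=E$. Each $F_i$ is then a copy of $F:=F_1=\Phi(E_{>1})$. For $m\ge i$, let $F_i^m=\Phi(S_{i+1}\vee\dots\vee S_m)$ be the corresponding fibre for $W_m$, and put $F^m=F_1^m$. We also write $\rho_m:F_i\to F_i^m$ for the induced retraction.

Projecting loops from $F_i$ to $E_{\ge i}$ and concatenating them defines the horizontal maps in the homotopy commutative square
$$\begin{array}{ccc}\prod_{i\ge1}\Omega F_i&\xrightarrow{\ \mu\ }&\Omega E\\ \downarrow&&\downarrow\\ \prod_{i\le m}\Omega F_i^m&\xrightarrow{\ \mu_m\ }&\Omega W_m.\end{array}\tag{2}$$
The map $\mu$ is continuous because the diameters of the tails tend to zero. Both $\mu$ and $\mu_m$ are weak equivalences by Proposition 3.1. For $\mu_m$, take $X_i$ to be a point when $i>m$. We will not need these maps to preserve loop multiplication.

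## 4. Homology of an infinite product

**Lemma 4.1.** Let $P=\prod_{i\ge1}\Omega V_i$, where the $V_i$ are bouquets, and let $z\in H_q(P)$.

1. The class $z$ is multispherical.
2. If $z$ maps to zero in every finite subproduct, then $z=0$.
3. If $p$ is prime and $z$ maps to a multiple of $p$ in every finite subproduct, then $z$ is a multiple of $p$.

*Proof.* By (2.1) we may replace $P$ by a countable product $\prod_{j\in J}Y_j$, where $Y_j=\Omega S^{a_j+1}$ and $a_j\ge1$. The factors with $a_j>q$ have a $q$-connected product and may be dropped. Then only finitely many different spaces $Y$ occur among the $Y_j$.

Let $K$ be a finite complex. Each group $[K,Y]$ is polycyclic, by induction on the cells of $K$, since the groups $\pi_l(Y)$ are finitely generated abelian. So there are $g_{Y,1},\dots,g_{Y,s}\in[K,Y]$ such that every element is a product of powers of them, in this order. We may use the same $s$ for all $Y$. Any map $f=(f_j):K\to P$ then satisfies
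$$f_j\simeq g_{Y_j,1}^{\,e_1(j)}\cdots g_{Y_j,s}^{\,e_s(j)}\qquad(e_t(j)\in\mathbb Z).\tag{3}$$
Consequently $f$ factors up to homotopy through the *finite* product $\prod_YY^s$. The first map has coordinates $g_{Y,t}$, and the $j$-th coordinate of the second is the word in (3).

The homology of this finite product is free and multispherical, by (2.2) and the Künneth theorem. Every homology class of $P$ is carried by a finite complex, so part 1 follows. It also follows that every mod $p$ class of $P$ lifts to an integral class. Hence $H_*(P)$ is torsion-free.

For part 2 we may therefore work rationally. By the Milnor–Moore theorem [MM, Appendix] and the Poincaré–Birkhoff–Witt theorem, $H_*(P;\mathbb Q)$ is isomorphic, as a vector space, to the graded symmetric algebra on $\pi_*(P)\otimes\mathbb Q$. This isomorphism is natural for projections to subproducts. The class $z$ lies in the symmetric algebra on a finite-dimensional graded subspace $B$.

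For fixed $l$, the torsion subgroups of the $\pi_l(Y_j)$ have a common exponent. So $\pi_l(P)\otimes\mathbb Q$ embeds in $\prod_j(\pi_l(Y_j)\otimes\mathbb Q)$. Some finite projection is therefore injective on $B$, and hence on its symmetric algebra. This proves part 2.

For part 3, let $z$ be carried by $f:K\to P$. Choose a power $N$ of $p$ with $N>q$. Dividing the exponents in (3) by $N$ with remainder, write
$$f=u_1v_1^N\cdots u_sv_s^N\quad\text{in }[K,P],$$
where the $j$-th coordinate of $u_t$ is a power of $g_{Y_j,t}$ with exponent in $\{0,\dots,N-1\}$. Put $f'=u_1\cdots u_s$.

Multiplication in $[K,P]$ induces the convolution product on the $\mathbb F_p$-algebra $\operatorname{Hom}(H_*(K;\mathbb F_p),H_*(P;\mathbb F_p))$. Let $\varepsilon$ be the unit of this algebra. We have $(v_t)_*=\varepsilon+\nu_t$, where $\nu_t$ vanishes in degree $0$. Thus
$$(v_t^N)_*=(\varepsilon+\nu_t)^N=\varepsilon+\nu_t^N,$$
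which equals $\varepsilon$ in degrees below $N$. So $f$ and $f'$ agree on $H_q(K;\mathbb F_p)$.

Only finitely many pairs (target, homotopy class) occur among the coordinates of $f'$. Let $J_0\subset J$ be a finite set of representatives, and let $\mathrm{pr}$ be the projection to $\prod_{J_0}Y_j$. Let $\delta:\prod_{J_0}Y_j\to P$ repeat the coordinates accordingly. Then $f'\simeq\delta\circ\mathrm{pr}\circ f'$. The mod $p$ reduction $\bar z$ of $z$ therefore satisfies $\bar z=\delta_*\mathrm{pr}_*\bar z=0$. ∎

## 5. Detection by finitely many spheres

A subgroup of a torsion-free abelian group is *pure* if the quotient is torsion-free. We use a standard fact about products of copies of $\mathbb Z$ (compare [S]).

**Lemma 5.1.** Let $A\subset\mathbb Z^J$ be pure. Every finite subset of $A$ lies in a finitely generated subgroup $B\subset A$ whose projection to $\mathbb Z^{J_0}$ is split injective for some finite $J_0\subset J$.

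*Proof.* Let $B$ be the smallest pure subgroup containing the subset. It has finite rank, so some finite projection is injective on it. Hence $B\cong\mathbb Z^r$. Write a basis as the rows of an $r\times J$ matrix. By purity the rows are independent modulo every prime, so the columns generate $\mathbb Z^r$. Choose finitely many columns that generate. ∎

Call a map $v:V\to F$ a *split bouquet* if $V$ is a bouquet and $\rho_mv:V\to F^m$ is split injective on homology for some $m$, and hence for all larger $m$. By (2.4), $\rho_mv$ then has a left homotopy inverse. In particular, $v$ is injective on homotopy groups.

Consider the following statement.

> $(*_q)$ For every $j\le q$, all classes in $H_j(\Omega E)$ are multispherical, and $H_j(\Omega E)\to\varprojlim_mH_j(\Omega W_m)$ is injective with pure image.

**Lemma 5.2.** Assume $(*_q)$, and let $j\le q+n$. Every map $f:K\to F$ from a finite complex of dimension at most $j$ factors up to homotopy through a split bouquet of dimension at most $j$.

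*Proof.* We induct on $j$. If $j\le1$, then $f$ is null-homotopic. Let $j\ge2$.

Since $E_{>1}\cong E$, formula (1) and $(*_q)$ identify $H_j(F)$ with a pure subgroup of a product of copies of $\mathbb Z$. The maps to $H_j(F^m)$ are a cofinal family of finite projections. By (2.6), each class in $H_j(F)$ comes from $\Phi(G)$ for some bouquet $G$. As $\Phi(G)$ is a wedge of spheres, the Hurewicz map $\pi_j(F)\to H_j(F)$ is onto.

By induction, the restriction of $f$ to the $(j-1)$-skeleton factors through a split bouquet $v:V\to F$ with $\dim V\le j-1$. By homotopy extension, $f$ factors through an extension of $v$ to a complex obtained from $V$ by attaching finitely many $j$-cells. Their attaching maps are null-homotopic in $F$, and hence in $V$. So $f$ factors through a map
$$(v,\alpha_1,\dots,\alpha_s):V\vee S^j\vee\dots\vee S^j\to F.$$

By Lemma 5.1, the Hurewicz images of the $\alpha_a$ lie in a finitely generated subgroup $B\subset H_j(F)$ that maps split injectively to $H_j(F^m)$ for large $m$. Choose $\beta_1,\dots,\beta_t\in\pi_j(F)$ whose Hurewicz images form a basis of $B$. Then $\alpha_a$ is the sum of an integer combination of the $\beta$'s and a class $\alpha_a'$ with zero Hurewicz image.

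By (2.5), each $\alpha'_a$ factors through a finite complex of dimension at most $j-1$. Apply the inductive hypothesis to the wedge of these complexes with $V$. We obtain a split bouquet $v':V'\to F$ with $\dim V'\le j-1$, through which $v$ and all the $\alpha'_a$ factor. Then $f$ factors through
$$(v',\beta_1,\dots,\beta_t):V'\vee S^j\vee\dots\vee S^j\to F.$$
This is a split bouquet: the condition holds below degree $j$ by the choice of $v'$, and in degree $j$ by the choice of $B$. ∎

**Proposition 5.3.** The statement $(*_q)$ holds for every $q$. Hence the conclusion of Lemma 5.2 holds for every $j$.

*Proof.* Since $\Omega E$ is path-connected, $(*_0)$ holds. Assume $(*_q)$ and let $z\in H_{q+1}(\Omega E)$. Using the weak equivalence $\mu$, we may carry $z$ by a map $K\to\prod_i\Omega F_i$, where $K$ is a finite complex of dimension at most $q+1$.

The coordinates of this map have adjoints $\Sigma K\to F_i$. Because $n\ge2$,
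$$\dim\Sigma K\le q+2\le q+n.$$
By Lemma 5.2, the adjoints factor through split bouquets $v_i:V_i\to F_i$. Thus $z$ is the image of a class $z'\in H_{q+1}(\prod_i\Omega V_i)$. It is multispherical by Lemma 4.1(1).

Given $l$, choose $m\ge l$ so that $\rho_mv_i$ has a left homotopy inverse for every $i\le l$. The projection $\prod_i\Omega V_i\to\prod_{i\le l}\Omega V_i$ then factors up to homotopy through the natural map to $\prod_{i\le m}\Omega F_i^m$. By (2), the image of $z'$ in $H_{q+1}(\prod_{i\le l}\Omega V_i)$ is therefore the image of $\rho_mz\in H_{q+1}(\Omega W_m)$ under a homomorphism.

If every $\rho_mz$ is zero, Lemma 4.1(2) gives $z'=0$, so $z=0$. If every $\rho_mz$ is divisible by a prime $p$, Lemma 4.1(3) shows that $z'$, and hence $z$, is divisible by $p$. This proves $(*_{q+1})$. ∎

*Proof of Theorem A(1).* Suppose that $\Psi_k(\alpha)=0$, and write $\theta(\alpha)=(\kappa_i)_i$. The retractions commute, so $\rho_m\kappa_i=0$ in $\pi_k(F_i^m)\subset\pi_k(W_m)$ for all $m\ge i$. By Proposition 5.3, $\kappa_i=v\circ\beta$ for a split bouquet $v$. Since $\rho_mv$ has a left homotopy inverse for large $m$, we get $\beta=0$. So every $\kappa_i$ vanishes, and $\alpha=0$ by Proposition 3.1. ∎

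## 6. Computation of the homotopy groups

### Generators

**Lemma 6.1.** For every $\kappa\in\pi_k(F)$ there are a bouquet $G$ of dimension less than $k$ and a map $G\to E_{>1}$ such that $\kappa$ comes from $\pi_k(\Phi(G))$.

*Proof.* Finitely many such maps can be combined by wedging their domains, so the classes with this property form a subgroup. We induct on $k$; for $k<n$ there is nothing to prove.

By (1), Proposition 5.3 and (2.6), the Hurewicz image of $\kappa$ comes from $H_k(\Phi(G))$ for a bouquet $G$ of dimension at most $k-n+1<k$. Since $\Phi(G)$ is a wedge of spheres, we may subtract a class coming from $\pi_k(\Phi(G))$ and assume that $\kappa$ has zero Hurewicz image.

By (2.5) and Proposition 5.3, $\kappa$ now factors through a map $v:V\to F$ from a bouquet of dimension less than $k$. Apply the inductive hypothesis to each sphere of $V$. Then $v$ lifts up to homotopy to a single $\Phi(G')$ of the required kind, and so does $\kappa$. ∎

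*Proof of Theorem A(2).* Apply (2.1) to $S^n\vee G$. The kernel $\pi_k(\Phi(G))$ is spanned by the classes $b\circ\gamma$ in which $b$ involves $S^n$. By Lemma 6.1, every element of $\pi_k(F_i)$ therefore has the stated form. Conversely, every class of that form lies in $\pi_k(E_{\ge i})$ and is killed by $r_{i+1}$. Now apply Proposition 3.1. ∎

### The torsion-free part

By Proposition 5.3, $U':=H_*(\Omega E)$ is a pure subring of $R$. Put $L'=h(\pi_*E)$. By (2.6) and (2.2), $L'$ generates the ring $U'$. Let $L''\subset U''$ be the corresponding groups for $E_{>1}$.

**Proposition 6.2.** Let $a\in R_w$ with $w\ge1$. Then $a\in L'$ if and only if $a$ is a Lie series and $\partial_ia\in U'$ for all $i$. Consequently, by induction on $w$, we have $L'\cap R_w=L_w$ and $U'\cap R_w=U_w$.

*Proof. Necessity.* Elements of $L'$ are Lie series by (2.2). By Lemma 6.1 and (2.2), the ring $U'$ is generated by $x_1$ and $L''$. Applied to a nonempty product of these generators, $\partial_1$ either gives zero or deletes an initial $x_1$. So $\partial_1$ maps positive-degree elements of $U'$ into $U'$. Permuting the spheres gives the same conclusion for every $\partial_i$.

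*Sufficiency.* Let $r_i$ act on $R$ by setting $x_1,\dots,x_{i-1}$ equal to zero. Then $a_i=r_ia-r_{i+1}a$ is a Lie series, and $\partial_ia_i=r_i\partial_ia\in H_*(\Omega E_{\ge i})$. It suffices to find $\kappa_i\in\pi_{wd+1}(F_i)$ with $h(\kappa_i)=a_i$, for then $h(\sum_i\kappa_i)$ and $a$ have the same truncations. Since $E_{\ge i}\cong E$, we may assume that $i=1$ and that every word of $a$ contains $x_1$.

*Step 1: elimination of $x_1$.* We use the elimination method of Lazard. For a word $u=x_{j_1}\cdots x_{j_r}$ not involving $x_1$, put
$$y(u)=[\dots[[x_1,x_{j_1}],x_{j_2}],\dots,x_{j_r}],\qquad y(1)=x_1.$$
Extend $y$ termwise to series. If $u$ is a series and $\ell$ is a Lie series, neither involving $x_1$, then
$$\partial_1y(u)=u,\qquad [y(u),\ell]=y(u\ell).\tag{4}$$
The first identity is immediate. The second can be checked on truncations. It holds for a variable $\ell$ by definition, and for an iterated bracket by the Jacobi identity. It holds for $\ell=b^2$, with $b$ a bracket of odd degree, because $2b^2=[b,b]$ and $R$ is torsion-free.

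Let $C_m$ be the span of the products $y(u_1)\cdots y(u_s)$, where $s\ge1$ and the $u_t$ are words in $x_2,\dots,x_m$. By (4) and the Leibniz rule, $C_m$ contains every iterated bracket of $x_1,\dots,x_m$ that involves $x_1$. It also contains their squares. Hence $\rho_ma\in C_m$.

Moreover, $\partial_1$ is injective on $C_m$. To see this, order the words of each length lexicographically, with $x_1$ the greatest letter. Then
$$\partial_1\bigl(y(u_1)\cdots y(u_s)\bigr)=u_1y(u_2)\cdots y(u_s)$$
has leading word $u_1x_1u_2\cdots x_1u_s$, and these leading words are distinct.

*Step 2: the series $a$ comes from $H_*(\Omega F)$.* Let $C\subset R$ be the unital subring generated by $y(U'')$. By (4), $[C,L'']\subset C$. So the span $U''C$ of products is closed under right multiplication by $x_1$ and by $L''$. It contains $1$, and therefore contains $U'$.

Write $\partial_1a=\sum_tu_tc_t$ as a finite sum with $u_t\in U''$ and $c_t\in C$. The series $a$ and $\sum_ty(u_t)c_t$ have the same image under $\partial_1$, and their $m$-th truncations lie in $C_m$. By Step 1 they are equal. Thus $a\in C$.

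The group $U''$ is spanned by products $h(\beta_1)\cdots h(\beta_r)$ with $\beta_t\in\pi_*(E_{>1})$. By (4),
$$y\bigl(h(\beta_1)\cdots h(\beta_r)\bigr)=\pm h[\dots[\iota_1,\beta_1],\dots,\beta_r],$$
and this Whitehead product lies in $\pi_*(F)$. So $C$, and in particular $a$, lies in the image of the ring $H_*(\Omega F)$.

*Step 3: the series $a$ is spherical.* A homology class of $\Omega F$ is carried by a finite complex. By Proposition 5.3 applied to the adjoint map, $a$ is the image of a class $z\in H_*(\Omega V)$ for a split bouquet $v:V\to F$. Choose $m$ and $s:F^m\to V$ with $s\rho_mv\simeq\mathrm{id}$.

Since $a$ is a Lie series, $\rho_ma=h(\beta)$ for some $\beta\in\pi_{wd+1}(W_m)$. Since $r_2a=0$, we may replace $\beta$ by $\beta-r_2\beta$ and assume that $\beta\in\pi_{wd+1}(F^m)$. The map $H_*(\Omega F^m)\to H_*(\Omega W_m)$ is injective by (2). Hence $(\Omega(\rho_mv))_*z=h(\beta)$ already in $H_*(\Omega F^m)$. Applying $s$ gives $z=h(s\beta)$. Thus $a=h(vs\beta)$, with $vs\beta\in\pi_{wd+1}(F)$. ∎

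### The torsion part

*Proof of Theorem A(3).* Let $T=\bigoplus_{w\ge1}\operatorname{Tors}\pi_k(S^{wd+1})$, which is a finite group. The kernel of $h$ on $\pi_k(W_m)$ is the torsion subgroup, by the Milnor–Moore theorem. It is annihilated by $|T|$, by (2.1). By Theorem A(1), the kernel of $h$ on $\pi_k(E)$ is also annihilated by $|T|$, so it is the torsion subgroup.

A torsion subgroup of bounded exponent is a direct summand and is a direct sum of cyclic groups [F]. By Proposition 6.2, the image of $h$ is $L_{(k-1)/d}$, or zero if $d\nmid k-1$. It remains to show that
$$\operatorname{Tors}\pi_k(E)=(\operatorname{Tors}\pi_kF)^{\mathbb N}$$
is isomorphic to $T^{\mathbb N}$.

We claim that the same groups $\mathbb Z/p^s$ occur as summands of $\pi_k(F)$ and of $T$. The retract $F^2$ of $F$ is a wedge containing every $S^{wd+1}$ with $w\ge1$, so every summand of $T$ of this form occurs in $\pi_k(F)$. Conversely, suppose that $\kappa$ generates a summand $\mathbb Z/p^s$ of $\pi_k(F)$. Write $\kappa=v\circ\beta$ for a split bouquet $v:V\to F$. As $v$ is injective on homotopy, $\beta$ generates a summand $\mathbb Z/p^s$ of $\pi_k(V)$. All spheres of $V$ have dimension congruent to $1$ modulo $d$, since $H_*(V)$ embeds in some $H_*(F^m)$. By (2.1), $\mathbb Z/p^s$ is a summand of $T$.

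So both $\operatorname{Tors}\pi_k(F)$ and $T$ are direct sums of nonzero free $\mathbb Z/p^s$-modules, indexed by the same finite set of prime powers. By Theorem A(1), each of these modules has cardinality at most $2^{\aleph_0}$. The countable power of such a module is free, because free and injective $\mathbb Z/p^s$-modules coincide, and it has rank $2^{\aleph_0}$. The two countable powers are therefore isomorphic. ∎

## 7. Surjectivity

*Proof of Theorem A(4).* By Proposition 3.1, $\Psi_k$ is a product of copies of the map $\pi_k(F)\to\varprojlim_m\pi_k(F^m)$.

Suppose first that $\pi_k(S^{wd+1})=0$ for all $w\ge3$. By (2.1),
$$\varprojlim_m\pi_k(F^m)=\pi_k(S^n)\times\prod_{j>1}\pi_k(S^{2d+1}),$$
where the factors correspond to $\iota_1$ and the products $[\iota_1,\iota_j]$. The first factor is clearly in the image. Composition on the right with $\gamma\in\pi_k(S^{2d+1})$ is additive, because the cross terms in $\pi_k(S^{2d+1}\vee S^{2d+1})$ vanish by hypothesis. So for arbitrary integers $e_j$, the class $[\iota_1,\sum_{j>1}e_j\iota_j]\circ\gamma$ maps to $(0,(e_j\gamma)_j)$. As $\pi_k(S^{2d+1})$ is finitely generated, $\Psi_k$ is onto.

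Now suppose that $0\ne\gamma\in\pi_k(S^{wd+1})$ with $w\ge3$. Put
$$b(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=[[[\dots[\alpha_1,\alpha_2],\dots,\alpha_2],\alpha_3],\alpha_4],$$
with $w-3$ copies of $\alpha_2$. The formal sum
$$\xi=\sum_{j\ge1}b(\iota_1,\iota_2,\iota_{2j+1},\iota_{2j+2})\circ\gamma$$
defines an element of $\varprojlim_m\pi_k(F^m)$. We show that it does not come from $\pi_k(F)$.

*A test class.* Let $D=(S^n)^3$, with factor inclusions $e_1,e_2,e_3$. Put $b_0=b(\iota_1,e_1,e_2,e_3)$ and $\eta=b_0\circ\gamma\in\pi_k(S^n\vee D)$. We claim that $\eta\ne0$.

If $\alpha\in\pi_a(\Phi(Y))$ has Hurewicz image $u$ under (1), and $\beta\in\pi_c(Y)$, with $a,c\ge2$, then $[\alpha,\beta]\in\pi_*(\Phi(Y))$ has Hurewicz image $\pm u\,h(\beta)$. Indeed, right multiplication is induced by the action of $\Omega Y$ on the fibre. By naturality it is enough to check the assertion for the fibre of $S^a\vee S^c\to S^c$, where both classes generate $H_{a+c-1}\cong\mathbb Z$.

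Thus $b_0$ has Hurewicz image $\pm h(e_1)^{w-3}h(e_2)h(e_3)$, which is a basis element of $H_*(\Omega D)$. By (2.4), $b_0:S^{wd+1}\to\Phi(D)$ has a left homotopy inverse. Hence $\eta\neq0$.

*A polynomial map.* Suppose that $\xi$ comes from $\kappa\in\pi_k(F)$. By Lemma 6.1, $\kappa=(1\vee g)\circ\kappa_0$ for a bouquet $G$, a map $g:G\to E_{>1}$ and a class $\kappa_0\in\pi_k(S^n\vee G)$. The set $A=[G,D]$ is a finite product of homotopy groups of $D$, and so is a finitely generated abelian group. Define
$$\varphi:A\to\pi_k(S^n\vee D),\qquad\varphi(a)=(1\vee a)\circ\kappa_0.$$

All $k$-fold differences of $\varphi$ vanish. Indeed,
$$\sum_{I\subset\{1,\dots,k\}}(-1)^{|I|}\varphi\Bigl(a_0+\sum_{i\in I}a_i\Bigr)$$
is the image of the corresponding universal class in $\pi_k(S^n\vee G_0\vee\dots\vee G_k)$, where the $G_i$ are copies of $G$. That class dies when any one of $G_1,\dots,G_k$ is collapsed. By (2.1), it is supported on basic products involving all of them. Such products have dimension greater than $k$, so the class is zero.

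Choose a finite quotient of the finitely generated group $\pi_k(S^n\vee D)$ in which $\eta$ survives. Let $\bar\varphi$ be the induced map to this quotient. By Newton's interpolation formula, the pullback of $\bar\varphi$ along a surjection $\mathbb Z^s\to A$ is a finite combination of products of binomial coefficients. These are periodic modulo any positive integer. So $\bar\varphi$ is constant on the cosets of a finite-index subgroup $A_0\subset A$.

*The contradiction.* For $j,l\ge1$, let $c_{jl}:E_{>1}\to D$ have as coordinates the retractions onto $S_2$, $S_{2j+1}$ and $S_{2l+2}$. Then $c_{jl}g=a_j+a'_l$ in $A$, where $a_j$ collects the first two coordinates and $a'_l$ the third. The map $1\vee c_{jl}$ factors through some $W_m$, so the definition of $\xi$ gives
$$\varphi(a_j+a'_l)=\begin{cases}\eta,&j=l,\\0,&j\ne l.\end{cases}$$
Choose $j\ne l$ with $a_j-a_l\in A_0$. Then $\bar\varphi(a_j+a'_l)=\bar\varphi(a_l+a'_l)$, although $\eta$ survives in the quotient. This is a contradiction. ∎

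**Corollary 7.1.** The groups $\pi_{3n-2}(E)$ and $\check\pi_{3n-2}(E)$ are not even abstractly isomorphic.

*Proof.* Modulo torsion they are $L_3$ and $\mathbb Z^{\mathbb N}$. For $c=\sum c_{jl}x_jx_l$, let $\sigma(c)$ be the matrix $(c_{jl}+(-1)^dc_{lj})$. Since $\sigma(L_2)=0$, every matrix in $\sigma(U_2)$ has finite rank. So $\sigma\partial_1$ maps $L_3$ to matrices of finite rank. The ranks are unbounded, as the elements $\sum_{j\le r}[[x_1,x_{2j}],x_{2j+1}]$ show.

By contrast, a homomorphism from $\mathbb Z^{\mathbb N}$ to the integer matrices of finite rank has bounded rank. Each matrix entry depends on finitely many coordinates, by Specker's theorem [S]. So the sets on which the rank is at most $r$ are closed, and by Baire's theorem one of them has interior. Taking differences bounds the rank on the sequences whose first $N$ coordinates vanish, for some $N$. Those sequences and $N$ further elements generate $\mathbb Z^{\mathbb N}$. ∎

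## 8. Singular homology

*Proof of Theorem B.* Proposition 6.2 gives $H_*(\Omega E)=U$. Let $\mathbb F$ be $\mathbb Q$ or $\mathbb F_p$. By purity, the connected Hopf algebra $U\otimes\mathbb F=H_*(\Omega E;\mathbb F)$ embeds in the inverse limit of the tensor algebras $A_m=H_*(\Omega W_m;\mathbb F)$.

We claim that every finitely generated graded Hopf subalgebra $B\subset U\otimes\mathbb F$ is a tensor algebra. The argument parallels Higman's for inverse limits of free groups [Hi]. Suppose that $B$ is generated in degrees at most $g$. Choose $m$ such that $B\to A_m$ is injective in those degrees, and let $B'$ be the image.

A connected graded Hopf algebra over a field is a free module over any Hopf subalgebra [MM, Theorem 4.4]. The length-one free $A_m$-resolution of $\mathbb F$ is therefore a free $B'$-resolution. So $\operatorname{Tor}_2^{B'}(\mathbb F,\mathbb F)=0$, and the connected graded algebra $B'$ is a tensor algebra. Lifting its free generators gives an algebra section $B'\to B$. The section is onto in degrees at most $g$, and hence is onto. This proves the claim.

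The algebra $U\otimes\mathbb F$ is the directed union of such subalgebras $B$. Hence
$$\operatorname{Tor}_s^{U\otimes\mathbb F}(\mathbb F,\mathbb F)=0\qquad(s\ge2).$$
The bar complex of $U$ is torsion-free. Apply the universal coefficient theorem to it, for every $\mathbb F$. It follows that $\operatorname{Tor}_s^U(\mathbb Z,\mathbb Z)$ is torsion-free for $s\ge1$ and zero for $s\ge2$.

Since $H_*(\Omega E)$ is torsion-free, the bar spectral sequence [M] takes the form
$$\operatorname{Tor}^U_{s,t}(\mathbb Z,\mathbb Z)\Longrightarrow H_{s+t}(E).$$
Apart from $\mathbb Z$ in bidegree $(0,0)$, only the column $s=1$ is nonzero. That column is $U_+/U_+^2$, where $U_+=\bigoplus_{w\ge1}U_w$. So $\widetilde H_{t+1}(E)$ is the degree $t$ part of the torsion-free group $U_+/U_+^2$. ∎

## 9. Failure of detection for other polyhedra

*Proof of Theorem C(2).* Let $Y$ be the shrinking wedge of the Moore spaces $S^2\cup_{2^j}e^3$, $j\ge1$. Let $X=S^2\vee Y$, and let $\iota$ be the class of the added sphere. By Proposition 3.1, $\pi_2(Y)=\prod_j\mathbb Z/2^j$.

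Let $a=(1,1,\dots)$, choose a $2$-adic integer $\lambda\notin\mathbb Q$, and put $b=\lambda a$. Consider
$$\alpha=[[\iota,a],b]-[[\iota,b],a]\in\pi_4(X).$$
In every finite subwedge, $b$ becomes an integer multiple of $a$. So $\alpha$ maps to zero in $\check\pi_4(X)$.

The elements $a$ and $b$ are linearly independent over $\mathbb Z$, since $\lambda\notin\mathbb Q$. Hence some homomorphism $\pi_2(Y)\to\mathbb Q^2$ sends them to a basis. After replacing $Y$ by a CW approximation, realize this homomorphism by a map $Y\to K(\mathbb Q^2,2)$.

The rational loop homology of $S^2\vee K(\mathbb Q^2,2)$ is the free product of the tensor algebra on $x$ and the exterior algebra on $s,t$, with all three generators in degree $1$. The image of $h(\alpha)$ in it is
$$\pm\bigl([[x,s],t]-[[x,t],s]\bigr).$$
The basis monomial $sxt$ has coefficient $\pm2$ in this element. Thus $\alpha\ne0$. ∎

Detection by finitely many pieces, proved for fundamental groups in [BK], therefore holds in every dimension for the Barratt–Milnor spheres, but not for all shrinking wedges of finite polyhedra.
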